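\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Gen}{Gen}
\DeclareMathOperator{\err}{err}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\Ep}{\mathrm{E}}
\renewcommand{\Pr}{\mathrm{P}}

\begin{document}

\title[Generators for low-weight halfspaces]{Pseudorandom Generators for
Intersections of Low-Weight Halfspaces with Polylogarithmic Dependence on the
Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an explicit pseudorandom generator that fools, with error
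$\delta$, every intersection of $m$ halfspaces on $\{-1,1\}^n$ whose weights
are integers of absolute value at most $W$. Its seed length is
$W^2\,\mathrm{polylog}(nm/\delta)$. Earlier generators need a seed that is
polynomial in $m$ or in $1/\delta$, even for intersections of majorities. As a
consequence, the fraction of feasible points of a $0/1$ integer program with
small coefficients can be estimated deterministically to inverse-polynomial
accuracy in quasipolynomial time. The proof shows that, except with probability
$\delta$, the constraints that are nearly tight at a random feasible point have
polylogarithmic approximate rank. It also gives a Gaussian approximation for
sums of bounded random vectors in $\R^m$ in which the thresholds move by only a
polylogarithmic amount, with no condition on the covariance matrix.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an $m\times n$ matrix whose entries are integers of absolute value
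at most $W$, let $b\in\R^m$, and let $x$ be uniformly distributed on
$\{-1,1\}^n$. The set $\{v\in\{-1,1\}^n:Av\leq b\}$ is an intersection of $m$
halfspaces of weight $W$. Up to an affine change of variables, it is the
feasible set of a $0/1$ integer program. The case $W=1$ already contains CNF
formulas, conjunctions of majorities, and systems of cardinality constraints.
For a map $\Gen:\{0,1\}^N\to\{-1,1\}^n$ and a uniform seed
$\omega\in\{0,1\}^N$, put
\begin{equation}\label{eq: err}
\err_{m,W}(\Gen):=\sup_{A,b}\,\big|\Pr(A\Gen(\omega)\leq b)-\Pr(Ax\leq b)\big|,
\end{equation}
where $A$ and $b$ range as above. The problem is to find a generator that is
explicit, meaning computable in polynomial time, and that achieves
$\err_{m,W}(\Gen)\leq\delta$ with a small seed length $N$.

Two special cases are well understood. A single halfspace can be fooled with a
seed that is nearly logarithmic in $n/\delta$ \cite{GKM18}, and a CNF formula
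with a seed that is polylogarithmic in $nm/\delta$ \cite{B09,R09}. For
intersections of halfspaces, polylogarithmic dependence on $m$ was obtained by
Harsha, Klivans and Meka \cite{HKM12} under a regularity condition, and by
Servedio and Tan \cite{ST17} for the class in (\ref{eq: err}), with
$N=\mathrm{poly}(\log n,\log m,W,1/\delta)$. O'Donnell, Servedio and Tan
\cite{OST22} then reached
\begin{equation}\label{eq: OST}
N=\mathrm{poly}(\log m,1/\delta)\cdot\log n
\end{equation}
for arbitrary weights. These bounds exceed $n$ once $\delta$ is a sufficiently
small negative power of $n$. Generators with polylogarithmic dependence on
$1/\delta$ are also known, but they pay a power of $m$. The seed length is
$O((m\log(m/\delta)+\log n)\log(m/\delta))$ in \cite{GOWZ10} and
$O(n^{1/2}m^{1/4}\log n\log(n/\delta))$ in \cite{KKLMO20}. A recent overview is
given in \cite{QYZZ26}.

In particular, for $n$ majorities and error $1/n$, each of these constructions
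uses $n^{\Omega(1)}$ random bits. To our knowledge it has remained open, even
for $W=1$, whether
\begin{equation}\label{eq: question}
N\ \text{\emph{can be polylogarithmic in}}\ n,\ m\ \text{\emph{and}}\ 1/\delta\
\text{\emph{simultaneously}}.
\end{equation}

We show that $N=W^2\,\mathrm{polylog}(nm/\delta)$ suffices. This establishes
(\ref{eq: question}) whenever the weights are polylogarithmic, which is the
regime of \cite{ST17}. For arbitrary weights we do not resolve
(\ref{eq: question}).

The factor $\mathrm{poly}(1/\delta)$ in \cite{HKM12,ST17,OST22} has a common
source. Those proofs smooth the indicator of the polytope and discard a layer
around its boundary, so the layer must have width of order $\delta$ or less. We
keep the layer and show that only a few linear forms matter inside it. With
probability $1-\delta$, all nearly tight constraints lie close to the span of
polylogarithmically many of them. After a random restriction, membership can
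therefore be decided by querying a few linear forms and then evaluating a CNF
formula, and such tests are fooled by standard generators.

Section \ref{sec: prg} states the main theorem and its consequences. Section
\ref{sec: prob} contains the two probabilistic theorems behind it: a Gaussian
approximation and a bound on the rank of the nearly tight constraints. Both
rest on a lemma about Gaussian vectors, stated in Section \ref{sec: key}. The
appendices collect the results that we quote and give the proofs.

\subsection{Notation}
We write $[m]=\{1,\dots,m\}$, and a prime on a vector or matrix denotes
transposition. Inequalities between vectors hold coordinatewise, and a scalar
added to a vector is added to each coordinate. For $J\subset[m]$, $w_J$ is the
corresponding subvector of $w\in\R^m$, and $\Sigma_J$ is the corresponding
principal submatrix of an $m\times m$ matrix $\Sigma$. We assume throughout
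that $n,m\geq3$ and $0<\delta\leq1/2$, and we put
\[
\ell:=\log(nm/\delta).
\]
The letter $C$ denotes universal constants, not always the same one. A quantity
is \emph{polylogarithmic} if it is at most $C\ell^C$.

\section{A Generator for Intersections of Low-Weight Halfspaces}\label{sec: prg}

The main result bounds the seed length needed to control (\ref{eq: err}).

\begin{theorem}[Generator with Polylogarithmic Seed]\label{thm: prg}
For all $n,m,\delta$ and every integer $W\geq1$, there is an explicit map
$\Gen:\{0,1\}^N\to\{-1,1\}^n$ such that
\[
\err_{m,W}(\Gen)\leq\delta\quad\text{and}\quad N\leq CW^2\ell^C.
\]
\end{theorem}

\begin{remark}[Scope of Theorem \ref{thm: prg}]
(i) If $W$ is polylogarithmic in $n$, and $m$ and $1/\delta$ are at most
quasipolynomial in $n$, then the seed length is polylogarithmic in $n$. If
$W\leq n^{0.49}$, the seed length remains $o(n)$ for $m$ and $1/\delta$ as
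large as $\exp(n^c)$, where $c>0$ is a constant.

(ii) The exponent $C$ that comes from our proof is large, and we have not tried
to optimize it. When $\delta$ is constant, (\ref{eq: OST}) is the better bound.
\end{remark}

\begin{remark}[Origin of the construction]
The generator consists of known parts. It applies iterated pseudorandom
restrictions, as introduced by Ajtai and Wigderson \cite{AW89}, and fills each
restriction using Nisan's generator \cite{N92} and bounded independence. The
use of branching programs to fool halfspaces follows Meka and Zuckerman
\cite{MZ13}, and sparse constraints are treated as CNF formulas as in
\cite{ST17,OST22}. The new part is the analysis, through Theorem
\ref{thm: rank} below.
\end{remark}

Enumerating the seeds gives a counting algorithm.

\begin{corollary}[Deterministic Counting]\label{cor: count}
Given a $0/1$ integer program with $n$ variables, $m$ constraints, and integer
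coefficients of absolute value at most $W$, a deterministic algorithm estimates
the fraction of feasible points within $\pm\delta$ in time $\exp(CW^2\ell^C)$
times a polynomial in the input length. If the fraction exceeds $\delta$, the
algorithm also finds a feasible point.
\end{corollary}

Since a small error is now inexpensive, larger classes follow by taking linear
combinations.

\begin{corollary}[Thresholds and Functions of Polytopes]\label{cor: more}
For every integer $k\geq1$, an explicit generator with seed length
$CW^2(k\ell)^C$ fools the following tests with error $\delta$:
\begin{itemize}
\item[(i)] the event that at most $k$ out of $m$ given halfspaces of weight $W$
are violated;
\item[(ii)] every Boolean function of $k$ intersections, each of at most $m$
halfspaces of weight $W$.
\end{itemize}
\end{corollary}

The tests in (i) were studied in \cite{QYZZ26}. The generator there allows
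arbitrary weights, and its seed length is polynomial in $1/\delta$.

\section{Gaussian Approximation and Nearly Tight Constraints}\label{sec: prob}

In this section $X_1,\dots,X_n$ are independent random vectors in $\R^m$ that
satisfy
\begin{itemize}
\item[(B)] $\Ep[X_{ij}]=0$ \emph{and} $|X_{ij}|\leq1$ \emph{for all} $i\in[n]$
\emph{and} $j\in[m]$.
\end{itemize}
Put $S:=\sum_{i=1}^nX_i$ and $\Sigma:=\Ep[SS']$, and let $Y\sim N(0,\Sigma)$.
The sum is not normalized. In the application, $S=Ax/W$.

\begin{theorem}[Gaussian Approximation with a Polylogarithmic Shift]
\label{thm: levy}
Under {\em (B)}, for every $b\in\R^m$,
\[
\Pr(S\leq b)\leq2\,\Pr(Y\leq b+C\ell^C)+\delta.
\]
\end{theorem}

\begin{remark}[Comparison with other approximations]
Zaitsev's theorem \cite{Z87}, recalled in Lemma \ref{lem: zaitsev}, gives an
inequality of this type for all Borel sets and without the factor $2$, but its
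shift is polynomial in $m$. Central limit theorems for polytopes and
rectangles, such as \cite{HKM12} and the recent \cite{CCKK26,LM26}, depend on
$m$ only through $\log m$. They compare the two probabilities at the same
threshold, so their error cannot in general be of smaller order than
$n^{-1/2}$. We need to compare the probabilities of quasipolynomially many thin
polyhedra, and this requires a much smaller additive error.
\end{remark}

The next definition describes the feasible points at which many robustly
independent constraints are nearly tight.

\begin{definition}[Points near a face of high codimension]\label{def: E}
For a positive semidefinite $m\times m$ matrix $\Sigma$, a vector $b\in\R^m$,
an integer $d\geq1$, and numbers $s,\Lambda>0$, let $\mE_\Sigma(b,s,d,\Lambda)$
be the set of all $w\leq b$ for which some $J\subset[m]$ with $|J|=d$ satisfies
\[
w_J\geq b_J-s\quad\text{and}\quad\det\Sigma_J\geq(\Lambda s)^{2d}.
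\]
\end{definition}

\begin{theorem}[Rank of the Nearly Tight Constraints]\label{thm: rank}
There are an integer $d\geq1$ and numbers $\Lambda,s_0\geq1$, all
polylogarithmic and depending only on $n,m,\delta$, such that under {\em (B)},
\[
\Pr\big(S\in\mE_\Sigma(b,s,d,\Lambda)\big)\leq\delta
\quad\text{for all } b\in\R^m \text{ and } s\geq s_0.
\]
\end{theorem}

The Littlewood--Offord theorem for polytopes in \cite{OST22} bounds the
probability that at least one constraint is nearly tight, and that probability
is only polynomially small. Theorem \ref{thm: rank} is a counterpart for high
codimension.

\section{Key Lemma}\label{sec: key}

Both theorems of Section \ref{sec: prob} are deduced from the following
Gaussian version of Theorem \ref{thm: rank}.

\begin{lemma}[Key Lemma]\label{lem: key}
Let $Y\sim N(0,\Sigma)$ in $\R^m$, where $\Sigma$ is arbitrary. For every
$b\in\R^m$, $s>0$ and integer $d\geq1$,
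\[
\Pr\big(Y\in\mE_\Sigma(b,s,d,1500d^3)\big)
\leq8m^2\exp\Big(-\frac{d}{2\log(6m)}\Big).
\]
\end{lemma}

The right-hand side is at most $\delta$ for some $d\leq C\log^2(m/\delta)$. A
union bound over $J$ gives only $\binom md\Lambda^{-d}$, which is useless when
$\Lambda$ and $d$ are polylogarithmic in $m$. In codimension one, the analogous
improvement on the union bound is Nazarov's inequality \cite{N03}. Our proof
uses Macbeath regions \cite{M52}, a standard tool for random polytopes
\cite{BL88}, after a Gaussian projection to dimension $d$. Random projections
were applied to generators for polytopes in \cite{CDS19}.

\appendix

\section{Results Quoted from the Literature}

\begin{lemma}[Zaitsev's coupling]\label{lem: zaitsev}
Let $V$ be a sum of independent centered random vectors in $\R^k$, each of
Euclidean norm at most $\tau$, and let $Z$ be centered Gaussian with the
covariance matrix of $V$. For every $h>0$, the vectors $V$ and $Z$ can be
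coupled so that
\[
\Pr(\|V-Z\|_2>h)\leq Ck^{5/2}\exp\big(-h/(Ck^{5/2}\tau)\big).
\]
\end{lemma}

This is Theorem 1.1 of \cite{Z87} combined with the Strassen--Dudley theorem.

\begin{lemma}[Sandwiching polynomials, \cite{B09,R09}]\label{lem: bazzi}
Let $\chi:\{-1,1\}^n\to\{0,1\}$ be a CNF formula with at most $M$ clauses, and
let $0<\varepsilon\leq1/2$. There are polynomials $\chi^-\leq\chi\leq\chi^+$ of
degree at most $C\log^2(M/\varepsilon)$ with
$\Ep[\chi^+(x)-\chi^-(x)]\leq\varepsilon$.
\end{lemma}

\begin{lemma}[Nisan's generator, \cite{N92}]\label{lem: nisan}
An explicit generator with seed length $O(\log n\log(nQ/\varepsilon))$ fools,
with error $\varepsilon$, every branching program of width $Q$ that reads its
$n$ input bits once, in their natural order.
\end{lemma}

\begin{lemma}[Bernstein's inequality under limited independence]
\label{lem: bernstein}
There is a universal constant $c_0\geq1$ with the following property. Let $t$
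be even, and let $\xi_1,\dots,\xi_n$ be $t$-wise independent and centered, with
$|\xi_i|\leq1$ and $\Var(\xi_i)\leq p$. Then for every $\varphi\in\R^n$,
\[
\Pr\Big(\Big|\sum_i\varphi_i\xi_i\Big|
>c_0\big(\sqrt{tp}\,\|\varphi\|_2+t\|\varphi\|_\infty\big)\Big)\leq e^{-t}.
\]
\end{lemma}

\begin{proof}
The $t$-th moment of the sum is the same as under full independence. By
Bernstein's inequality, its $t$-th root is at most
$C(\sqrt{tp}\,\|\varphi\|_2+t\|\varphi\|_\infty)$; see Chapter 2 of
\cite{BLM13}. Now apply Markov's inequality.
\end{proof}

\section{Proof for Section \ref{sec: key}}

For a bounded polytope $P$ of dimension $k$ and a point $u\in P$, define the
centered Macbeath region and its relative volume by
\[
M_P(u):=\{h:u+h\in P,\ u-h\in P\},\qquad
v_P(u):=\frac{\vol_k(M_P(u))}{\vol_k(P)}.
\]
The region $M_P(u)$ is convex. When $k=0$ we set $v_P=1$.

\begin{lemma}\label{lem: macbeath}
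Let $P$ be a bounded polytope of dimension $d\geq1$ with at most $M$ facets,
let $U$ be uniform on $P$, and let $\eta:=1/\log(12dM)$. Then
\[
\Pr\big(v_P(U)\leq(24ed)^{-d}\big)\leq2e^{-\eta d}.
\]
\end{lemma}

\begin{proof}
Keep $d$, $M$ and $\eta$ fixed, and note that $\eta<1/2$. For $0\leq k\leq d$,
let $\Psi_k$ be the supremum of $\Ep[v_P(U)^{-\eta}]$ over all $k$-dimensional
polytopes with at most $M$ facets. Thus $\Psi_0=1$.

Fix such a polytope $P\subset\R^k$ with $k\geq1$. By Fubini's theorem,
\[
\int_P\vol_k\big(P\cap(2u-P)\big)\,du=2^{-k}\vol_k(P)^2,
\]
so some interior point $u_0$ has $v_P(u_0)\geq2^{-k}$. (This averaging argument
is due to Stein \cite{S56}.) Decompose $P$ into the cones over its facets $F$
with apex $u_0$, and let $\pi_F$ be the fraction of the volume that lies in the
cone over $F$. We may then generate
\[
U=(1-\alpha)V+\alpha u_0,
\]
where $F$ is drawn with probability $\pi_F$, the point $V$ is uniform on $F$,
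and $\alpha$ is independent of $(F,V)$ with density $k(1-\alpha)^{k-1}$ on
$[0,1]$.

We use two lower bounds on $v_P(U)$. First, convexity gives
$M_P(U)\supset\alpha M_P(u_0)$, and hence
\begin{equation}\label{eq: deep}
v_P(U)\geq(\alpha/2)^k.
\end{equation}
Second, suppose that $\alpha\leq\alpha_0:=1/(12d)$. The region $M_P(U)$
contains $(1-\alpha)M_F(V)$. It also contains $\pm\alpha(u_0-V)$, because $V$
and $V+2\alpha(u_0-V)$ belong to $P$. It therefore contains the bipyramid
spanned by these sets. Comparing the volume of the bipyramid with that of the
cone over $F$, we get
\begin{equation}\label{eq: shallow}
v_P(U)\geq2\alpha(1-\alpha)^{k-1}\pi_Fv_F(V)\geq\alpha\,\pi_F\,v_F(V).
\end{equation}

Each $F$ has at most $M$ facets, and $\sum_F\pi_F^{1-\eta}\leq M^\eta$ by
H\"older's inequality. Using (\ref{eq: deep}) when $\alpha>\alpha_0$ and
(\ref{eq: shallow}) otherwise,
\[
\Psi_k\leq(24d)^{\eta d}+\frac{k\alpha_0^{1-\eta}}{1-\eta}M^\eta\,\Psi_{k-1}
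\leq(24d)^{\eta d}+\frac12\Psi_{k-1}.
\]
The last step holds because $(M/\alpha_0)^\eta=e$ and
$k\alpha_0/(1-\eta)\leq1/6$. By induction $\Psi_d\leq2(24d)^{\eta d}$, and
Markov's inequality completes the proof.
\end{proof}

\subsection*{Proof of Lemma \ref{lem: key}}
Write $\Lambda:=1500d^3$ and $\mE:=\mE_\Sigma(b,s,d,\Lambda)$. We may assume
that $d\leq m$, since otherwise $\mE$ is empty. The plan is to realize $Y$,
approximately, as the image of a uniform point of $[0,1]^d$ under a random
affine map.

\medskip
\textbf{Step 1}. Let $Z_0,\dots,Z_d$ be independent copies of $Y$, let $\Gamma$
be the $m\times d$ matrix with columns $Z_1,\dots,Z_d$, and let $U$ be uniform
on $[0,1]^d$ and independent of them. By the pigeonhole principle, there is
$\nu\in[1,1+d]$ such that $1+\|U\|_2^2\in[\nu,\nu+1/m]$ with probability at
least $1/(md)$. Put
\[
\widetilde Y:=(Z_0+\Gamma U)/\sqrt\nu.
\]
Given $U$, this vector has law $N(0,\tau\Sigma)$ with
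$\tau=(1+\|U\|_2^2)/\nu$. For $\tau\in[1,1+1/m]$, the density of $N(0,\Sigma)$
with respect to $N(0,\tau\Sigma)$ is at most $\tau^{m/2}\leq2$. Therefore
\begin{equation}\label{eq: key1}
\Pr(Y\in\mE)\leq2md\,\Pr(\widetilde Y\in\mE).
\end{equation}

\medskip
\textbf{Step 2}. Condition on $(U,\widetilde Y)$ with $\widetilde Y\in\mE$.
Let $J$ be the lexicographically first set that witnesses this membership, and
let $\Gamma_J$ be the $d\times d$ matrix formed by the rows of $\Gamma$ indexed
by $J$. By Gaussian regression, the conditional law of
$\Sigma_J^{-1/2}\Gamma_J(I_d+UU')^{1/2}$ is that of a fixed matrix plus a
matrix of independent standard normal entries.

In such a matrix, the distance of a given row from the span of the preceding
rows is below $1/(2d)$ with probability at most $1/(2d)$. Its determinant is
thus at least $(2d)^{-d}$ in absolute value with probability at least $1/2$.
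On that event, since $\nu\leq1+d$ and $\det(I_d+UU')\leq1+d$,
\begin{equation}\label{eq: det}
|\det(\Gamma_J/\sqrt\nu)|\geq\frac{(\Lambda s)^d}{(2d)^d(1+d)^{(d+1)/2}}
\geq\Big(\frac{\Lambda s}{4d^2}\Big)^d.
\end{equation}

Consider the polytope
\[
P:=\{u\in[0,1]^d:(Z_0+\Gamma u)/\sqrt\nu\leq b\}.
\]
It contains $U$. Every $h\in M_P(U)$ satisfies
$|(\Gamma h)_j|/\sqrt\nu\leq b_j-\widetilde Y_j\leq s$ for $j\in J$, so
(\ref{eq: det}) implies $\vol_d(M_P(U))\leq(8d^2/\Lambda)^d$. Removing the
conditioning,
\begin{equation}\label{eq: key2}
\Pr(\widetilde Y\in\mE)\leq
2\,\Pr\big(U\in P,\ \vol_d(M_P(U))\leq(8d^2/\Lambda)^d\big).
\end{equation}

\medskip
\textbf{Step 3}. Now condition instead on $(Z_0,\Gamma)$. This fixes $P$, which
has at most $m+2d\leq3m$ facets. If $\vol_d(P)\leq e^{-d}$, the event on the
right of (\ref{eq: key2}) has probability at most $e^{-d}$. Otherwise that
event implies
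\[
v_P(U)\leq(8ed^2/\Lambda)^d\leq(24ed)^{-d}.
\]
Given $U\in P$, the point $U$ is uniform on $P$, so Lemma \ref{lem: macbeath}
applies. In both cases the probability is at most $2\exp(-d/\log(36m^2))$.
Combining this with (\ref{eq: key1}) and (\ref{eq: key2}) proves the lemma.
\qed

\section{Proofs for Section \ref{sec: prob}}

\subsection{A query procedure}\label{sec: procedure}
The following procedure tries to decide whether $z+y\leq b$, where $z\in\R^m$
is known and only a few coordinates of $y\in\R^m$ may be read. It is used both
here and in Appendix \ref{sec: prg proofs}.

Given an integer $d\geq1$ and numbers $\Lambda\geq1$ and
$\delta_0\in(0,1/2]$, put
\begin{equation}\label{eq: parameters}
\begin{gathered}
K:=\lceil\log_2(2nm)\rceil,\qquad D:=dK^2,\qquad
\lambda:=\frac1{40\Lambda K},\\
t:=2\big\lceil\log\big(4(m+1)^{D+1}/\delta_0\big)\big\rceil.
\end{gathered}
\end{equation}
Note that $t\geq D+1$. Fix also $\kappa\geq1$, $\rho\geq2\kappa$, and a
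positive semidefinite $m\times m$ matrix $\Sigma$ with diagonal entries at most
$n$.

Equip $\R^m$ with the inner product defined by $G:=\Sigma+\kappa^2I_m$, and let
$e_1,\dots,e_m$ be the standard basis. By a \emph{pair} we mean $(J,j)$ with
$J\subset[m]$, $|J|\leq D$ and $j\in[m]$. There are at most
$(m+1)^{D+1}\leq\delta_0e^t/4$ pairs. For each pair, let $\theta_{J,j}$ be the
component of $e_j$ that is $G$-orthogonal to the span of $\{e_k:k\in J\}$, and
let $\sigma_{J,j}$ be its $G$-norm. The vector $\theta_{J,j}$ is supported on
$J\cup\{j\}$, so
\begin{equation}\label{eq: theta}
\theta_{J,j}'\Sigma\,\theta_{J,j}\leq\sigma_{J,j}^2,\qquad
\|\theta_{J,j}\|_1\leq\sqrt{D+1}\,\|\theta_{J,j}\|_2\leq t\sigma_{J,j}/\kappa.
\end{equation}
Since $e_j-\theta_{J,j}$ is supported on $J$, the prediction
\[
\widehat w_j:=z_j+y_j-\theta_{J,j}'y
\]
can be computed from $z$ and $y_J$.

The procedure starts with $J=\emptyset$ and repeats the following steps.
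\begin{enumerate}
\item If $\widehat w_j>b_j+\lambda\sigma_{J,j}$ for some $j$, it
\emph{rejects}.
\item Otherwise, call $j$ \emph{undecided} if $\sigma_{J,j}\geq\rho$ and
$\widehat w_j>b_j-\lambda\sigma_{J,j}$. If no index is undecided, it
\emph{passes}.
\item Otherwise, if $|J|=D$, it \emph{fails}. If $|J|<D$, it takes an undecided
$j$ with the largest $\sigma_{J,j}$, breaking ties by index, reads $y_j$, and
adds $j$ to $J$.
\end{enumerate}
Call $y$ \emph{good} if $|\theta_{J,j}'y|\leq\lambda\sigma_{J,j}$ for all
pairs.

\begin{lemma}\label{lem: procedure}
Let $y$ be good, and put $w:=z+y$.
\begin{itemize}
\item[(i)] If the procedure rejects, then $w\not\leq b$.
\item[(ii)] If it passes with final set $J$, then $w\leq b+2\lambda\rho$, and
$w_j\leq b_j$ whenever $\sigma_{J,j}\geq\rho$.
\item[(iii)] If it fails, then for some $r\in\{2^k\rho:k=0,\dots,K-1\}$, every
$\widetilde w$ with $\|\widetilde w-w\|_\infty\leq\lambda\rho$ belongs to
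$\mE_\Sigma(b+5\lambda r,10\lambda r,d,\Lambda)$.
\end{itemize}
\end{lemma}

\begin{proof}
At every stage $|w_j-\widehat w_j|\leq\lambda\sigma_{J,j}$ for all $j$. This
gives (i) and (ii).

For (iii), attach to each of the $D$ indices read the value of $\sigma_{J,j}$
at the time it was read. These values satisfy
$4\kappa^2\leq\rho^2\leq\sigma_{J,j}^2\leq n+\kappa^2$. Hence $\kappa^2\leq n$,
the diagonal entries of $G$ are at most $2n$, and the values lie in
$[\rho,2^K\rho)$. So for one of the $K$ listed numbers $r$, there is a set $T$
of $dK$ indices whose values lie in $[r,2r)$.

Each $j\in T$ was undecided when it was read, so $w_j\geq b_j-4\lambda r$. Next
consider any stage at which an element of $T$ was read. If $\sigma_{J,k}<2r$ at
that stage, then $w_k\leq b_k+4\lambda r$, because the procedure did not
reject. If $\sigma_{J,k}\geq2r$, then $k$ was not undecided, by the choice in
step (3), and so $w_k\leq b_k$. Since $\rho\leq r$, we conclude that
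\begin{equation}\label{eq: tight}
\widetilde w\leq b+5\lambda r,\qquad \widetilde w_T\geq b_T-5\lambda r.
\end{equation}

It remains to find a large minor of $\Sigma_T$. Gram--Schmidt
orthogonalization in the order of reading gives $\det G_T\geq r^{2dK}$. Every
eigenvalue of $G_T$ is at most $2nm\leq2^K$. If the $d$-th largest eigenvalue
were below $r^2/2$, then, since $r\geq2$,
\[
\det G_T\leq2^{dK}(r^2/2)^{dK-d}=r^{2dK}(2/r^2)^d<r^{2dK},
\]
which is impossible. Thus $\Sigma_T$ has $d$ eigenvalues that are at least
$r^2/2-\kappa^2\geq r^2/4$. The sum of its principal minors of order $d$ is the
$d$-th elementary symmetric function of its eigenvalues, so this sum is at
least $(r^2/4)^d$. There are $\binom{dK}{d}\leq(eK)^d$ such minors. Hence some
$T_0\subset T$ with $|T_0|=d$ satisfies
\[
\det\Sigma_{T_0}\geq\Big(\frac{r^2}{4eK}\Big)^d\geq\Big(\frac r{4K}\Big)^{2d}
=(\Lambda\cdot10\lambda r)^{2d}.
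\]
Together with (\ref{eq: tight}), this proves (iii).
\end{proof}

\subsection*{Proof of Theorem \ref{thm: levy}}
Let $Y_1,\dots,Y_n$ be independent, and independent of the $X_i$, with
$Y_i\sim N(0,\Ep[X_iX_i'])$. We replace the $Y_i$ by the $X_i$ in blocks, as in
the version of Lindeberg's method used in \cite{HKM12}. Each replacement is
analyzed through the query procedure.

Put $\delta_0:=\delta/(12n)$. Choose $d\leq C\ell^2$ so that the bound in Lemma
\ref{lem: key} is at most $\delta_0/K$, put $\Lambda:=1500d^3$, and adopt
(\ref{eq: parameters}). With a universal constant $C_1\geq1$ to be fixed in
Step 2, define in turn
\[
q:=\frac{\lambda^2}{48t},\quad B:=\Big\lceil\frac{3\log n}q\Big\rceil,\quad
a:=2C_1Bt^5,\quad\kappa:=\frac{10at^2}\lambda,\quad\rho:=2\kappa.
\]
The numbers $1/\lambda,t,1/q,B,a$ and $\rho$ are polylogarithmic. For
$R\subset[n]$, let
\[
S^R:=\sum_{i\notin R}X_i+\sum_{i\in R}Y_i.
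\]
We claim that every nonempty $R$ has a subset $L$ with $|L|\geq q|R|/2$ such
that, for all $b\in\R^m$,
\begin{equation}\label{eq: one block}
\Pr(S^{R\setminus L}\leq b)\leq e^{1/(2B)}\Pr(S^R\leq b+4\lambda\rho)+6\delta_0.
\end{equation}
The claim implies the theorem. Indeed, starting from $R=[n]$ and removing such
subsets, we reach the empty set after at most $\min(B,n)$ steps. Chaining the
inequalities gives
\[
\Pr(S\leq b)\leq2\Pr(Y\leq b+4\lambda\rho B)+12n\delta_0.
\]
To prove the claim, fix $R$, and set up the procedure with the matrix
$\Sigma^R:=\sum_{i\in R}\Ep[X_iX_i']$ in place of $\Sigma$.

\medskip
\textbf{Step 1}. We choose $L$. For a pair, abbreviate $\theta=\theta_{J,j}$
and $\sigma=\sigma_{J,j}$. Pairs with $\sigma=0$ have $\theta=0$ and can be
ignored. By (B) and (\ref{eq: theta}),
\[
|\theta'X_i|\leq\|\theta\|_1\leq\beta\sigma,\qquad
\sum_{i\in R}\Var(\theta'X_i)\leq\sigma^2,\qquad
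\text{where }\beta:=\frac\lambda{10at}.
\]
Note that $(t+1)\beta^2\leq q$. Call $L$ \emph{balanced} if
$\sum_{i\in L}\Var(\theta'X_i)\leq3q\sigma^2$ for all pairs.

Put each element of $R$ into $L$ independently with probability $q$. A sum $V$
of independent $[0,1]$-valued variables has $\Ep[e^V]\leq e^{2\Ep[V]}$, and so
$\Pr(V>2\Ep[V]+t)\leq e^{-t}$. Consequently, even after conditioning on
$i_0\in L$ for a fixed $i_0\in R$, the inequality
\[
\sum_{i\in L}\Var(\theta'X_i)\leq2q\sigma^2+(t+1)\beta^2\sigma^2
\]
fails for a given pair with probability at most $e^{-t}$. By a union bound,
$\Pr(L\text{ is balanced}\mid i_0\in L)\geq1/2$. Summing over $i_0$ gives
$\Ep[|L|\,1\{L\text{ is balanced}\}]\geq q|R|/2$. We fix a balanced $L$ with
$|L|\geq q|R|/2$.

Let $\xi\in\R^m$ be independent of everything else, with independent
coordinates of density $e^{-|\cdot|/a}/(2a)$. Define
\[
z:=\sum_{i\notin R}X_i+\sum_{i\in R\setminus L}Y_i,\qquad
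y^X:=\sum_{i\in L}X_i+\xi,\qquad y^Y:=\sum_{i\in L}Y_i+\xi.
\]
Then $z+y^X=S^{R\setminus L}+\xi$ and $z+y^Y=S^R+\xi$. For each pair,
Bernstein's inequality gives
\[
\Pr\Big(\Big|\sum_{i\in L}\theta'X_i\Big|>\frac{\lambda\sigma}2\Big)
\leq2\exp\Big(-\frac{\lambda^2/8}{3q+\beta\lambda/6}\Big)\leq2e^{-t},
\]
and the same bound holds for the $Y_i$. Except with probability $me^{-t}$ we
have $\|\xi\|_\infty\leq at$. In that case $\|\xi\|_\infty\leq\lambda\rho$, and
$|\theta'\xi|\leq\beta\sigma at\leq\lambda\sigma/2$ for all pairs. Hence, for
each of $y=y^X$ and $y=y^Y$,
\begin{equation}\label{eq: good}
\Pr\big(y\text{ is good and }\|\xi\|_\infty\leq\lambda\rho\big)\geq1-\delta_0.
\end{equation}

\medskip
\textbf{Step 2}. Run the procedure with the threshold vector $b+\lambda\rho$.
Let $P_X$ and $P_Y$ be the probabilities that it does not reject on the inputs
$(z,y^X)$ and $(z,y^Y)$. We show that
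\begin{equation}\label{eq: transfer}
P_X\leq e^{1/(2B)}P_Y+\delta_0.
\end{equation}
The noise $\xi$ serves to turn a coupling into a multiplicative bound, as in
the Laplace mechanism of \cite{DMNS06}.

Condition on $z$, which is independent of $(y^X,y^Y)$. For $|J|\leq D$, the
event that the procedure ends with final set $J$ and does not reject has the
form $\{y_J\in\Omega_J\}$ for a Borel set $\Omega_J$. These events are
disjoint. The restriction of each $X_i$ to $J$ has Euclidean norm at most
$\sqrt t$. If $C_1$ is large enough, Lemma \ref{lem: zaitsev} therefore couples
the restrictions to $J$ of $\sum_{i\in L}X_i$ and $\sum_{i\in L}Y_i$ so that
their $\ell_1$-distance exceeds $C_1t^5$ with probability at most $e^{-t}$. A
translation of $\ell_1$-norm at most $C_1t^5$ changes the density of $\xi_J$ by
a factor of at most $\exp(C_1t^5/a)=e^{1/(2B)}$. Thus
\[
\Pr(y^X_J\in\Omega_J)\leq e^{1/(2B)}\Pr(y^Y_J\in\Omega_J)+e^{-t}.
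\]
Summing over the at most $(m+1)^D$ sets $J$ proves (\ref{eq: transfer}).

\medskip
\textbf{Step 3}. By (\ref{eq: good}) and Lemma \ref{lem: procedure}(i),
\[
\Pr(S^{R\setminus L}\leq b)\leq P_X+\delta_0.
\]
Now consider the run on $(z,y^Y)$, on the event in (\ref{eq: good}). If the
procedure passes, Lemma \ref{lem: procedure}(ii) gives
$S^R\leq b+4\lambda\rho$. If it fails, Lemma \ref{lem: procedure}(iii) places
$S^R$ in one of $K$ fixed sets of the form
$\mE_{\Sigma^R}(\cdot,\cdot,d,\Lambda)$. Given $\sum_{i\notin R}X_i$, the
vector $S^R$ is a translate of $N(0,\Sigma^R)$, so by Lemma \ref{lem: key} this
has probability at most $\delta_0$. Therefore
\[
P_Y\leq\Pr(S^R\leq b+4\lambda\rho)+2\delta_0.
\]
The last two displays and (\ref{eq: transfer}) yield (\ref{eq: one block}).
\qed

\subsection*{Proof of Theorem \ref{thm: rank}}
The set $\mE:=\mE_\Sigma(b,s,d,\Lambda)$ is a union of overlapping polyhedra.
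We capture a constant fraction of its probability by well-separated polyhedra,
using exponential shifts as in \cite{MPX13}, and apply Theorem \ref{thm: levy}
to each of them.

Choose $d\leq C\ell^2$ so that the bound in Lemma \ref{lem: key} is at most
$\delta/8$, and put $\Lambda:=6000d^4$. Let $\Delta\geq1$ be the shift in
Theorem \ref{thm: levy} for dimension $m+m^d$ and error $\delta/(4m^d)$. Put
$s_0:=16\Delta\log(4m^d)$, which is polylogarithmic, and let $s\geq s_0$.

Let $\mJ$ be the family of all $J\subset[m]$ with $|J|=d$ and
$\det\Sigma_J\geq(\Lambda s)^{2d}$. For $J\in\mJ$, let
$f_J(w):=d^{-1}\sum_{j\in J}(b_j-w_j)$. Let $\zeta=(\zeta_J)_{J\in\mJ}$ consist
of independent exponential variables with mean $16\Delta$. For $h\geq0$, let
$P_J(h)$ be the polyhedron defined by
\begin{gather*}
w\leq b+h,\qquad f_J(w)\leq2s+h,\\
\tfrac12\big\{(f_J(w)-\zeta_J)-(f_{I}(w)-\zeta_{I})\big\}\leq-2\Delta+h
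\quad\text{for all }I\in\mJ\setminus\{J\}.
\end{gather*}

\medskip
\textbf{Step 1}. We show that every fixed $w\in\mE$ lies in $\bigcup_JP_J(0)$
with probability at least $1/2$ over $\zeta$. Let $J_*$ minimize
$f_J(w)-\zeta_J$. Fix $J$ and condition on the other shifts. Up to a null set,
$J_*=J$ if and only if $\zeta_J$ exceeds a certain number $c$, and $J$ is the
minimizer by a margin of $4\Delta$ if $\zeta_J>c+4\Delta$. For every real $c$,
\[
\Pr(\zeta_J>c+4\Delta)\geq e^{-1/4}\Pr(\zeta_J>c).
\]
Summing over $J$, the margin is at least $4\Delta$ with probability at least
$e^{-1/4}\geq3/4$. By the choice of $s_0$, we also have $\max_J\zeta_J\leq s$
with probability at least $3/4$. In that case
$f_{J_*}(w)\leq\min_Jf_J(w)+s\leq2s$. When both events occur,
$w\in P_{J_*}(0)$.

By Fubini's theorem, we can now fix $\zeta$ so that
\begin{equation}\label{eq: cover}
\Pr(S\in\mE)\leq2\sum_{J\in\mJ}\Pr(S\in P_J(0)).
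\end{equation}

\medskip
\textbf{Step 2}. The polyhedron $P_J(0)$ is defined by at most $m+m^d$ linear
forms, each with a coefficient vector of $\ell_1$-norm at most one. The images
of the $X_i$ under these forms satisfy (B), so Theorem \ref{thm: levy} gives
\[
\Pr(S\in P_J(0))\leq2\Pr(Y\in P_J(\Delta))+\delta/(4m^d).
\]
The sets $P_J(\Delta)$ are disjoint, because $J$ is the unique minimizer of
$f_I(w)-\zeta_I$ for $w\in P_J(\Delta)$. Moreover, for $w\in P_J(\Delta)$ the
numbers $b_j+\Delta-w_j$ are nonnegative, and their sum over $j\in J$ is at
most $d(2s+2\Delta)\leq4ds$. Since $\Lambda s=1500d^3\cdot4ds$, this shows that
\[
P_J(\Delta)\subset\mE_\Sigma(b+\Delta,4ds,d,1500d^3).
\]
Lemma \ref{lem: key} now gives $\sum_J\Pr(Y\in P_J(\Delta))\leq\delta/8$. By
(\ref{eq: cover}), $\Pr(S\in\mE)\leq2(\delta/4+\delta/4)=\delta$.
\qed

\section{Proofs for Section \ref{sec: prg}}\label{sec: prg proofs}

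\subsection*{Proof of Theorem \ref{thm: prg}}
Put $\delta_0:=\delta/(18n)$ and $\gamma:=1/(2W)$. Take $d,\Lambda,s_0$ from
Theorem \ref{thm: rank} with error $\delta_0/K$, and adopt
(\ref{eq: parameters}). With $c_0$ as in Lemma \ref{lem: bernstein}, define
\[
\kappa:=\frac{2c_0t^2}\lambda,\qquad
\rho:=\max\Big(2\kappa,\frac{s_0}\lambda\Big),\qquad
\tau:=\frac\gamma{4c_0t}.
\]
Let $p$ be the largest power of $1/2$ with $c_0\sqrt{tp}\leq\gamma/(4\rho)$,
and let $B:=\lceil p^{-1}\log(2n/\delta)\rceil$. Then $B\leq CW^2\ell^C$. If
$B>n$, the identity map on $n$ bits is already a suitable generator. We
therefore assume that $B\leq n$, which implies $W\leq n$ and $1/p\leq n$.

\medskip
\textbf{Step 1}. We describe the generator. Put $Q:=(2nW+1)^D$. Let $k$ be the
degree given by Lemma \ref{lem: bazzi} for $m2^{3c_0t}$ clauses and error
$\delta_0/Q$, and put $\varepsilon:=\delta_0/(4Q(n+1)^k)$. A \emph{round}
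consists of two independent objects:
\begin{itemize}
\item a set $L\subset[n]$ whose indicators $1\{i\in L\}$ are $t$-wise
independent with mean $p$;
\item a string $u\in\{-1,1\}^n$, obtained by multiplying, coordinatewise, a
$t$-wise independent uniform string and an independent output of the generator
in Lemma \ref{lem: nisan} for width $2Q$ and error $\varepsilon$.
\end{itemize}
The string $u$ is $t$-wise independent. It also fools the programs of Lemma
\ref{lem: nisan}, since that class is closed under negating inputs. With the
usual construction of limited independence by polynomials over a finite field,
a round uses polylogarithmically many random bits.

The generator draws $B$ independent rounds. Its $i$-th output bit is the bit
$u_i$ of the first round in which $i\in L$, and it is $1$ if there is no such
round. This map is explicit, and its seed length is at most $CW^2\ell^C$.

Let $f(v):=1\{Av\leq b\}$, with $A$ and $b$ as in (\ref{eq: err}). Let
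$v(L,u,x)$ be the string that agrees with $u$ on $L$ and with $x$ elsewhere. In
Steps 2--4 we prove that, for one round and an independent uniform $x$,
\begin{equation}\label{eq: one round}
\big|\Ep[f(v(L,u,x))]-\Ep[f(x)]\big|\leq9\delta_0.
\end{equation}
We call this situation the \emph{pseudorandom case}. In the \emph{uniform
case}, $u$ is replaced by an independent uniform string, so that $v(L,u,x)$ is
uniform.

\medskip
\textbf{Step 2}. We approximate $f$ by a simpler test. Without changing $f$,
move each $b_j$ to a half-integer, and then divide $A$ and $b$ by $W$. The
entries of $A$ now lie in $[-1,1]$, and
\begin{equation}\label{eq: margin}
|(Av)_j-b_j|\geq\gamma\quad\text{for all }v\in\{-1,1\}^n\text{ and }j\in[m].
\end{equation}
Let $A_1,\dots,A_n$ be the columns of $A$. Run the procedure of Section
\ref{sec: procedure} with
\[
\Sigma:=AA',\qquad z:=\sum_{i\notin L}x_iA_i,\qquad y:=\sum_{i\in L}u_iA_i.
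\]
Thus $w=z+y=Av(L,u,x)$.

For a pair $(J,j)$, abbreviate $\sigma=\sigma_{J,j}$,
$\varphi=A'\theta_{J,j}$ and $H=\{i:|\varphi_i|>\tau\}$. Then
$\theta_{J,j}'y=\sum_{i\in L}\varphi_iu_i$, and (\ref{eq: theta}) gives
$\|\varphi\|_2\leq\sigma$ and $\|\varphi\|_\infty\leq t\sigma/\kappa$. Call
$(L,u)$ \emph{typical} if the following hold for all pairs:
\begin{itemize}
\item[(T.1)] $|\sum_{i\in L}\varphi_iu_i|\leq\lambda\sigma$;
\item[(T.2)] if $\sigma<\rho$, then
$|\sum_{i\in L\setminus H}\varphi_iu_i|\leq\gamma/2$;
\item[(T.3)] if $\sigma<\rho$, then $|L\cap H|\leq3c_0t$.
\end{itemize}
For a given pair, and in either case, each condition fails with probability at
most $e^{-t}$. For (T.1) and (T.2), apply Lemma \ref{lem: bernstein} to the
variables $u_i1\{i\in L\}$ and use
\[
c_0(\sqrt{tp}+t^2/\kappa)\leq\lambda,\qquad
c_0(\sqrt{tp}\,\rho+t\tau)\leq\gamma/2.
\]
For (T.3), apply it to the variables $1\{i\in L\}-p$ with $i\in H$, and use
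$p|H|\leq p\rho^2/\tau^2\leq t$. So in either case $(L,u)$ is typical with
probability at least $1-\delta_0$.

Define a $\{0,1\}$-valued test $F$ as follows. If the procedure rejects or
fails, or if $L$ violates (T.3), then $F:=0$. Otherwise the procedure passes
with some final set $J$, and $F$ is the indicator of the event that
\begin{equation}\label{eq: cnf}
\widehat w_j+\sum_{i\in L\cap H}\varphi_iu_i\leq b_j
\quad\text{for all }j\text{ with }\sigma_{J,j}<\rho,
\end{equation}
where $\varphi$ and $H$ belong to the pair $(J,j)$.

If $(L,u)$ is typical and the procedure does not fail, then $F=f(v(L,u,x))$.
Indeed, $y$ is good by (T.1), so parts (i) and (ii) of Lemma
\ref{lem: procedure} account for a rejection and for the constraints with
$\sigma_{J,j}\geq\rho$. For the other constraints, (T.2) shows that the
left-hand side of (\ref{eq: cnf}) is within $\gamma/2$ of $w_j$. By
(\ref{eq: margin}), it lies on the same side of $b_j$ as $w_j$ does.

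\medskip
\textbf{Step 3}. We show that each of $\Ep[F]$ and
$\Pr(\text{the procedure fails})$ differs by at most $2\delta_0$ between the
two cases. Fix $L$ and $x$. Each $y_j$ takes at most $2nW+1$ values, so the
procedure is a decision tree with at most $Q$ leaves, and each leaf corresponds
to an event $\{y_J=c\}$. On this event the predictions $\widehat w_j$ are
constant. If $L$ satisfies (T.3), each inequality in (\ref{eq: cnf}) then
depends on at most $3c_0t$ bits of $u$. Consequently both $F$ and the indicator
of failure are sums of at most $Q$ functions of the form
\begin{equation}\label{eq: leaf}
1\{y_J=c\}\,\chi(u),
\end{equation}
where $|J|\leq D$ and $\chi$ is a CNF formula, possibly constant, with at most
$m2^{3c_0t}$ clauses.

Take polynomials $\chi^-\leq\chi\leq\chi^+$ of degree at most $k$ from Lemma
\ref{lem: bazzi}, with error $\delta_0/Q$. Since $\Ep[|\chi^\pm(x)|]\leq2$,
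each of their at most $(n+1)^k$ Fourier coefficients is at most $2$ in absolute
value. The product of $1\{y_J=c\}$ with a monomial in $u$ is the difference of
two functions computed by programs of width $2Q$, which record the partial sums
of $y_J$ and one parity bit. Its expectation therefore differs by at most
$2\varepsilon$ between the two cases. By sandwiching, the expectation of
(\ref{eq: leaf}) differs by at most
\[
\delta_0/Q+4(n+1)^k\varepsilon=2\delta_0/Q.
\]
Summing over the leaves and averaging over $L$ and $x$ proves the assertion.

\medskip
\textbf{Step 4}. In the uniform case, $w$ has the law of $\sum_ix_iA_i$. These
summands satisfy (B), and their sum has covariance matrix $\Sigma$. If $(L,u)$
is typical and the procedure fails, Lemma \ref{lem: procedure}(iii) places $w$
in one of $K$ fixed sets $\mE_\Sigma(b+5\lambda r,10\lambda r,d,\Lambda)$,
where $10\lambda r\geq\lambda\rho\geq s_0$. By Theorem \ref{thm: rank}, this
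has probability at most $\delta_0$.

In the uniform case, then, the probability that $(L,u)$ is atypical or that the
procedure fails is at most $2\delta_0$. By Step 3, the procedure fails with
probability at most $4\delta_0$ in the pseudorandom case. By Step 2, $F$
differs from $f(v(L,u,x))$ with probability at most $2\delta_0$ in the uniform
case and at most $5\delta_0$ in the pseudorandom case. Adding the error
$2\delta_0$ in $\Ep[F]$ proves (\ref{eq: one round}).

\medskip
\textbf{Step 5}. For $0\leq h\leq B$, let $x^{(h)}$ be the string whose bits
are assigned by the first $h$ rounds where possible, and are independent and
uniform elsewhere. Fixing some variables of an intersection of $m$ halfspaces
of weight $W$ gives another such intersection. We may therefore apply
(\ref{eq: one round}) conditionally on the first $h-1$ rounds, which gives
\[
\big|\Ep[f(x^{(h)})]-\Ep[f(x^{(h-1)})]\big|\leq9\delta_0.
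\]
The string $x^{(0)}$ is uniform, and $x^{(B)}$ equals the output of the
generator except with probability $n(1-p)^B\leq\delta/2$. Since $B\leq n$, the
total error is at most $9n\delta_0+\delta/2=\delta$.
\qed

\subsection*{Proof of Corollary \ref{cor: count}}
The change of variables from $\{0,1\}^n$ to $\{-1,1\}^n$ preserves the
coefficient matrix and alters only the right-hand sides. Evaluate the
constraints on the outputs of all $2^N$ seeds and report the feasible fraction.
If the true fraction exceeds $\delta$, at least one output is feasible.
\qed

\subsection*{Proof of Corollary \ref{cor: more}}
On the cube, the complement of a halfspace of weight $W$ is again a halfspace
of weight $W$. Specifying the set of violated constraints therefore splits the
event in (i) into at most $(m+1)^k$ disjoint intersections of $m$ such
halfspaces. A function as in (ii) is a multilinear polynomial in the $k$
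indicators, and the absolute values of its coefficients sum to at most $4^k$.
Each monomial is the indicator of an intersection of at most $km$ halfspaces.
Both claims follow from Theorem \ref{thm: prg}, applied with $km$ halfspaces
and error $\delta/(m+1)^k$.
\qed

\begin{thebibliography}{99}
\bibitem{AW89}
Ajtai, M. and Wigderson, A. (1989). Deterministic simulation of probabilistic
constant depth circuits. {\em Adv. Comput. Res.} \textbf{5} 199--222.
\bibitem{BL88}
B\'ar\'any, I. and Larman, D.G. (1988). Convex bodies, economic cap coverings,
random polytopes. {\em Mathematika} \textbf{35} 274--291.
\bibitem{B09}
Bazzi, L. (2009). Polylogarithmic independence can fool DNF formulas.
{\em SIAM J. Comput.} \textbf{38} 2220--2272.
\bibitem{BLM13}
Boucheron, S., Lugosi, G. and Massart, P. (2013). {\em Concentration
Inequalities}. Oxford University Press.
\bibitem{CDS19}
Chattopadhyay, E., De, A. and Servedio, R. (2019). Simple and efficient
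pseudorandom generators from Gaussian processes. {\em Proc. Computational
Complexity Conference}.
\bibitem{CCKK26}
Chernozhukov, V., Chetverikov, D., Kato, K. and Koike, Y. (2026). Sharp
high-dimensional Gaussian approximations over rectangles without covariance
restrictions. arXiv:2611.21474.
\bibitem{DMNS06}
Dwork, C., McSherry, F., Nissim, K. and Smith, A. (2006). Calibrating noise to
sensitivity in private data analysis. {\em Proc. Theory of Cryptography
Conference}.
\bibitem{GKM18}
Gopalan, P., Kane, D. and Meka, R. (2018). Pseudorandomness via the discrete
Fourier transform. {\em SIAM J. Comput.} \textbf{47} 2451--2487.
\bibitem{GOWZ10}
Gopalan, P., O'Donnell, R., Wu, Y. and Zuckerman, D. (2010). Fooling functions
of halfspaces under product distributions. {\em Proc. IEEE Conference on
Computational Complexity}.
\bibitem{HKM12}
Harsha, P., Klivans, A. and Meka, R. (2012). An invariance principle for
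polytopes. {\em J. ACM} \textbf{59}(6).
\bibitem{KKLMO20}
Kabanets, V., Koroth, S., Lu, Z., Myrisiotis, D. and Oliveira, I. (2020).
Algorithms and lower bounds for De Morgan formulas of low-communication leaf
gates. {\em Proc. Computational Complexity Conference}.
\bibitem{LM26}
Lopes, M.E. and Masini, R. (2026). High-dimensional Gaussian and bootstrap
approximation: near $1/\sqrt n$ rates with general covariance.
arXiv:2611.17923.
\bibitem{M52}
Macbeath, A.M. (1952). A theorem on non-homogeneous lattices.
{\em Ann. of Math.} \textbf{56} 269--293.
\bibitem{MZ13}
Meka, R. and Zuckerman, D. (2013). Pseudorandom generators for polynomial
threshold functions. {\em SIAM J. Comput.} \textbf{42} 1275--1301.
\bibitem{MPX13}
Miller, G.L., Peng, R. and Xu, S.C. (2013). Parallel graph decompositions using
random shifts. {\em Proc. ACM Symposium on Parallelism in Algorithms and
Architectures}.
\bibitem{N03}
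Nazarov, F. (2003). On the maximal perimeter of a convex set in $\R^n$ with
respect to a Gaussian measure. {\em Lecture Notes in Math.} \textbf{1807}
169--187. The bound for polytopes appears in Klivans, A., O'Donnell, R. and
Servedio, R. (2008), Learning geometric concepts via Gaussian surface area,
{\em Proc. IEEE Symposium on Foundations of Computer Science}.
\bibitem{N92}
Nisan, N. (1992). Pseudorandom generators for space-bounded computation.
{\em Combinatorica} \textbf{12} 449--461.
\bibitem{OST22}
O'Donnell, R., Servedio, R. and Tan, L.-Y. (2022). Fooling polytopes.
{\em J. ACM} \textbf{69}(2) 9:1--9:37.
\bibitem{QYZZ26}
Qin, M., Yao, P., Zhao, M. and Zhou, H. (2026). Fooling thresholds of
halfspaces. arXiv:2609.21329.
\bibitem{R09}
Razborov, A. (2009). A simple proof of Bazzi's theorem. {\em ACM Trans. Comput.
Theory} \textbf{1}(1).
\bibitem{ST17}
Servedio, R. and Tan, L.-Y. (2017). Fooling intersections of low-weight
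halfspaces. {\em Proc. IEEE Symposium on Foundations of Computer Science}.
arXiv:1704.04855.
\bibitem{S56}
Stein, S. (1956). The symmetry function in a convex body.
{\em Pacific J. Math.} \textbf{6} 145--148.
\bibitem{Z87}
Zaitsev, A.Yu. (1987). On the Gaussian approximation of convolutions under
multidimensional analogues of S.N. Bernstein's inequality conditions.
{\em Probab. Theory Related Fields} \textbf{74} 535--566.
\end{thebibliography}

\end{document}
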